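\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\K}{\mathcal K}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\pf}{\noindent{\bf Proof.}\ \ }
\newcommand{\eop}{\hfill$\blacksquare$\vskip8pt}

\begin{document}

\title{Calabi-Yau objects and tame representation type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over a derived tame algebra, almost all indecomposable perfect complexes are $1$-st Calabi-Yau objects. We prove the converse for every finite-dimensional algebra over an algebraically closed field. We also show that an algebra is tame as soon as, in each dimension, almost all indecomposable modules have the same $k$-dimension as their Auslander-Reiten translates. In both settings, wildness forces the exceptions to depend on quadratically many parameters. The result for modules strengthens the converse of Crawley-Boevey's theorem on homogeneous tubes, which is the subject of [ZX].
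\end{abstract}

\section{\bf Introduction}

Cibils and Zhang [CZ] proposed to study the Calabi-Yau (CY) condition one object at a time, in categories which need not be Calabi-Yau. They showed that an indecomposable $X$ is a $d$-th CY object exactly when there is an Auslander-Reiten triangle $X[d-1]\to Y\to X\to X[d]$. For $d=1$ this is the condition $\tau X\cong X$, which is typical of tame algebras. By Crawley-Boevey [CB], it holds for almost all indecomposable modules of each dimension over a tame algebra. By Bautista [Ba], it holds for almost all indecomposable complexes over a derived tame algebra.

The problem is whether this property characterizes tameness. For modules this was conjectured by Crawley-Boevey. The analogue for bocses is false ([BCLZ]), and a long proof for algebras, by reduction of matrix problems, is given in the preprint of Zhang and Xu [ZX]. To our knowledge the converse of Bautista's theorem has remained open.

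\vskip8pt

Our aim is to prove both converses, under much weaker hypotheses. The idea is to compare the CY objects with the remaining ones. A $1$-st CY object has zero ``defect'', while a projective module does not. We show that every indecomposable of defect zero is the cone of a composite $U\to P\to X$, where $P$ is one of a few fixed objects, and $X$ and $U[1]$ have no summand of defect zero (\S3). Such a composite involves only linearly many parameters, whereas wildness produces quadratically many (\S4). It follows that an algebra, of any global dimension, is derived tame if and only if almost all indecomposable perfect complexes are $1$-st CY objects. In fact, over a connected derived wild algebra no proper subgroup of the Grothendieck group contains the classes of almost all indecomposables (\S5). Lastly, an algebra is tame if and only if $\dim_k\tau M=\dim_kM$ for almost all indecomposable modules $M$ of each dimension (\S6).

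The implication $(ii)\Rightarrow(i)$ of Theorem 6.1 is the statement of [ZX], and we claim only a new proof of it. What goes beyond [ZX] is that an equality of two integers replaces the isomorphism $\tau M\cong M$, that any subquadratic set of exceptions is allowed, and the results of \S5. We do not use [ZX]. Bocses enter only through the theorems quoted in 2.4.

One question is left open. Is an algebra derived tame if almost all indecomposable perfect complexes are merely $\tau$-periodic? Corollary 5.3 gives a positive answer for connected algebras of finite global dimension whose Coxeter transformation has infinite order.

\section{\bf Background and preliminaries}

\subsection{} Throughout, $k$ is an algebraically closed field, $A$ is a finite-dimensional $k$-algebra, modules are finite-dimensional left modules, and $\dim=\dim_k$. ``Almost all'' means all but finitely many up to isomorphism. An interval is a finite interval of $\mathbb Z$.

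Let $\K=K^b(\operatorname{proj}A)$ be the category of perfect complexes. It is a Hom-finite Krull-Schmidt triangulated category. Each $Z\in\K$ is isomorphic to a {\em minimal} complex, that is, one with radical differential, and this complex is unique up to isomorphism of complexes. The {\em size} $|Z|$ is the total number of indecomposable summands of its terms. For an interval $I$, let $\K^I$ consist of the objects whose minimal complex is concentrated in degrees in $I$. Then $\K^I$ is closed under extensions and direct summands. The size is additive on direct sums and invariant under shifts, and $|Z|\le|Z'|+|Z''|$ for every triangle $Z'\to Z\to Z''\to Z'[1]$.

The cone of a chain map $g:U\to X$ is $X\oplus U[1]$ with differential $\left(\begin{smallmatrix}d&g\\0&-d\end{smallmatrix}\right)$.

\subsection{} Let $D=\Hom_k(-,k)$, and let $\nu=DA\otimes_A-:\K\to D^b(A\mbox{-mod})$ be the Nakayama functor. Following [CZ], a non-zero $X\in\K$ is a {\em $d$-th CY object} if $\Hom(X,-)\cong D\Hom(-,X[d])$ as functors on $\K$. Since $D\Hom(X,-)\cong\Hom(-,\nu X)$, this means $\nu X\cong X[d]$. The Auslander-Reiten triangle ending at an indecomposable $X\in\K$ starts at $\tau X=\nu X[-1]$ ([Hap]). So $X$ is a $1$-st CY object if and only if that triangle has the form $X\to Y\to X\to X[1]$; compare [CZ], Theorem 3.2.

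\subsection{} We identify a module $M$ with its minimal projective presentation, placed in degrees $-1$ and $0$. Then
\begin{equation}
|M|\le(1+\dim A)\dim M,\qquad \dim M\le|M|\dim A.
\end{equation}
The indecomposables of $\K^{[-1,0]}$ are the indecomposable modules and the objects $P[1]$ with $P$ indecomposable projective. Define the {\em defect} of $Z\in\K^{[-1,0]}$ by
$$\delta(Z)=\dim H^0(Z)-\dim H^{-1}(\nu Z).$$
It is additive on direct sums, but not on triangles. For a module $M$ we have $\delta(M)=\dim M-\dim\tau M$, where $\tau=D\operatorname{Tr}$. For $P\ne0$ projective, $\delta(P)=\dim P>0$ and $\delta(P[1])=-\dim\nu P<0$.

\subsection{} Put $\Sigma=k\langle x,y\rangle$. The algebra $A$ is {\em wild} if there is an $A$-$\Sigma$-bimodule $B$, free of finite rank over $\Sigma$, such that $B\otimes_\Sigma-$ preserves indecomposability and non-isomorphism of finite-dimensional modules. It is {\em derived wild} if there is a bounded complex $B$ of finitely generated projective $A\otimes\Sigma^{\rm op}$-modules such that $B\otimes_\Sigma-$, with values in $\K$, has the same two properties. For the definitions of tame and derived tame algebras see [Dr] and [BD]. We need only the following facts, and that derived tameness can be checked block by block.

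\begin{thm} {\em (Drozd [Dr]; Crawley-Boevey [CB])} The algebra $A$ is either tame or wild. If it is tame, then for each $d$ almost all indecomposable modules $M$ of dimension $d$ satisfy $\tau M\cong M$.
\end{thm}

The {\em cohomology dimension} of a complex $X$ is the sequence $(\dim H^j(X))_{j\in\mathbb Z}$.

\begin{thm} {\em (Bekkert-Drozd [BD]; Bautista [Ba])} The algebra $A$ is either derived tame or derived wild. If it is derived tame, then almost all indecomposables $X\in D^b(A\mbox{\em -mod})$ of any given cohomology dimension are perfect and admit an Auslander-Reiten triangle $X\to Y\to X\to X[1]$.
\end{thm}

\subsection{} Fix a graded projective $A$-module $Q$ of finite dimension. The differentials on $Q$ form an affine variety. A {\em family} $(Z_v)_{v\in V}$ is a morphism from a variety $V$ to such a variety of differentials, and its {\em dimension} is $\dim V$. A set of objects is {\em covered} by some families if each of its objects is isomorphic in $\K$ to a member of one of them.

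Let $\mathcal S$ be a class of indecomposables and $J$ an interval. Denote by $p_{\mathcal S,J}(m)$ the least $p\ge0$ such that the objects of $\mathcal S\cap\K^J$ of size at most $m$ are covered by finitely many families of minimal complexes, each of dimension at most $p$. This is the number of parameters of these objects. We call $\mathcal S$ {\em negligible} if
$$\lim_{m\to\infty}p_{\mathcal S,J}(m)/m^2=0\quad\mbox{for every interval }J.$$
If $\mathcal S$ has finitely many isoclasses of each cohomology dimension, then $p_{\mathcal S,J}=0$, so $\mathcal S$ is negligible. By (2.1), the same holds for a class of modules with finitely many isoclasses of each dimension.

\section{\bf Gluing along an indecomposable object}

In this section we build the objects of defect zero out of the other objects, using morphisms which factor through one fixed indecomposable.

\subsection{} Let $M,P\in\K$. A {\em gluing of $M$ along $P$} is a pair of morphisms
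$$U\stackrel{u}{\longrightarrow}P\stackrel{i}{\longrightarrow}X\qquad\mbox{with}\qquad\cone(iu)\cong M.$$
Its {\em weight} is $|U|+|X|$. We say that it {\em lies in} $\K^J$ if $X$ and $U[1]$ do. A direct summand can be moved from either end of a gluing to the other.

\begin{lem} Let $(u,i)$ be a gluing of $M$ along $P$ which lies in $\K^J$.

$(i)$ Let $U=U'\oplus V$ and $u=(u',v)$. Put $E=\cone(iv)$, with the canonical map $f:X\to E$. Then $U'\stackrel{u'}{\longrightarrow}P\stackrel{fi}{\longrightarrow}E$ is a gluing of $M$.

$(ii)$ Let $X=X'\oplus W$, and let $i'$ and $w$ be the components of $i$. Put $U''=\cone(wu)[-1]$, with the projection $q:U''\to U$. Then $U''\stackrel{uq}{\longrightarrow}P\stackrel{i'}{\longrightarrow}X'$ is a gluing of $M$.

In both cases the new gluing lies in $\K^J$, and the weight does not increase.
\end{lem}

\pf Represent the morphisms by chain maps. In $(i)$, both $\cone(iu)$ and $\cone(fiu')$ are $X\oplus V[1]\oplus U'[1]$, with off-diagonal components $iv$ and $iu'$. In $(ii)$, both $\cone(iu)$ and $\cone(i'uq)$ are $X'\oplus W\oplus U[1]$, with off-diagonal components $i'u$ and $wu$. The last assertion holds because $E$ is an extension of $V[1]$ by $X$, and $U''[1]$ is an extension of $U[1]$ by $W$. \eop

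\subsection{} We treat two settings at once. In each of them some indecomposables are called {\em null}, and an object $P$ is given.

\vskip4pt
(K) \ $L$ is a subgroup of $K_0(\K)$. An indecomposable is null if its class is in $L$. The object $P$ is any indecomposable which is not null.

(M) \ The null objects are the indecomposables $Z\in\K^{[-1,0]}$ with $\delta(Z)=0$. The object $P$ is an indecomposable projective module.
\vskip4pt

In both settings neither $P$ nor $P[1]$ is null. Everything in this paper rests on the following result.

\begin{thm} In the setting {\em (K)} or {\em (M)}, let $M$ be null with $\Hom(P,M)\ne0$. Let $J$ be an interval with $M,P,P[1]\in\K^J$; in {\em (M)} take $J=[-1,0]$. Then $M$ has a gluing $U\to P\to X$ which lies in $\K^J$, has weight at most $|M|+2|P|$, and is such that neither $X$ nor $U[1]$ has a null direct summand.
\end{thm}

\subsection{} We construct a sequence of gluings $U_n\stackrel{u_n}{\longrightarrow}P\stackrel{i_n}{\longrightarrow}X_n$ of $M$. Choose $0\ne\varphi:P\to M$ and a triangle
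$$U_0\stackrel{u_0}{\longrightarrow}P\stackrel{\varphi}{\longrightarrow}M\longrightarrow U_0[1].$$
Put $X_0=P$ and $i_0=1$. This gluing lies in $\K^J$ and has weight at most $|M|+2|P|$.

Given the $n$-th gluing, write $U_n=U_n'\oplus V_n$ and $u_n=(u_n',v_n)$, where $V_n[1]$ is a sum of null objects and $U_n'[1]$ has no null summand. Apply Lemma 3.1$(i)$. It gives a triangle
\begin{equation}
V_n\stackrel{i_nv_n}{\longrightarrow}X_n\stackrel{f_n}{\longrightarrow}E_n\longrightarrow V_n[1]
\end{equation}
and a gluing $U'_n\to P\to E_n$. Next write $E_n=X_{n+1}\oplus W_n$, where $W_n$ is a sum of null objects and $X_{n+1}$ has no null summand. Apply Lemma 3.1$(ii)$ to obtain the $(n+1)$-st gluing.

Let $g_n:X_n\to X_{n+1}$ be the component of $f_n$, so that $i_{n+1}=g_ni_n$. All these gluings lie in $\K^J$ and have weight at most $|M|+2|P|$. No $X_n$ has a null summand.

\begin{lem} Each $i_n$ is left minimal: every $e\in\End(X_n)$ with $ei_n=i_n$ is invertible. In particular $i_n\neq0$ if $X_n\neq 0$.
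\end{lem}

\pf Suppose that $e$ is not invertible. By Fitting's lemma $X_n=X^1\oplus X^2$, where $e$ preserves both summands and is nilpotent on $X^2\ne0$. Since $i_n=e^Ni_n$ for all $N$, the component $P\to X^2$ of $i_n$ vanishes. So $X^2$ is a direct summand of $\cone(i_nu_n)\cong M$. Then $X^2\cong M$ is a null summand of $X_n$, a contradiction. \eop

The next argument is a variant of the lemma of Harada and Sai [HS], for objects which may be decomposable.

\begin{lem} Some $g_n$ is a split monomorphism.
\end{lem}

\pf Take the $X_n$ to be minimal complexes and the $g_n$ to be chain maps, and represent $i_n$ by $g_{n-1}\cdots g_0$. Complexes of $A$-modules concentrated in $J$ are the modules over a finite-dimensional algebra. In this module category form the direct limit $X_\infty$ of the $X_n$, with canonical maps $\pi_n:X_n\to X_\infty$.

The dimensions of the $X_n$ are bounded. Hence $X_\infty$ is finite-dimensional, and so finitely presented. Thus for some $n$ there is a chain map $s:X_\infty\to X_n$ with $\pi_ns=1$. Then $\pi_n(s\pi_0-i_n)=0$. As $X_0$ is finite-dimensional, we may increase $n$, composing $s$ with the transition maps, so that $s\pi_0=i_n$. Now
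$$(s\pi_{n+1}g_n)\,i_n=s\pi_{n+1}i_{n+1}=s\pi_0=i_n.$$
By Lemma 3.3, $s\pi_{n+1}g_n$ is invertible in $\K$. \eop

\subsection{} The defect is needed only to keep the sequence from collapsing.

\begin{lem} We have $X_n\ne0$ for all $n$.
\end{lem}

\pf In the setting (K), the triangle (3.1) and the choice of $V_n$ and $W_n$ give $[X_{n+1}]\equiv[E_n]\equiv[X_n]$ modulo $L$. So $[X_n]\equiv[P]\not\equiv0$.

Consider the setting (M). For a morphism $i:P\to Z$, let $a(i)$ be the dimension of the image of $H^0(i):P\to H^0(Z)$. Since $P$ is a projective module, $a(i)>0$ if and only if $i\ne0$. We prove by induction that
\begin{equation}
\delta(X_n)\ge a(i_n)>0.
\end{equation}
For $n=0$ both numbers are $\dim P$. Assume (3.2), and drop the index $n$. The triangle (3.1) gives exact sequences
$$H^0(V)\to H^0(X)\to H^0(E)\to H^0(V[1])\to0,$$
$$H^{-1}(\nu X)\to H^{-1}(\nu E)\to H^{-1}(\nu V[1]).$$
Let $N$ be the kernel of $H^0(f)$. Since $\delta(V[1])=0$, these sequences give
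$$\delta(E)\ge\delta(X)-\dim N.$$
The module $N$ is the image of $H^0(iv)$, so it is contained in the image of $H^0(i)$. Therefore $a(fi)=a(i)-\dim N$, and
$$\delta(E)\ge a(fi).$$

We claim that $fi\ne0$. Otherwise $i=ivt$ for some $t:P\to V$. Since $i\ne0$ and $\End(P)$ is local, $vt$ is invertible. Then $P[1]$ is a summand of $V[1]$, although it is not null. This proves the claim.

It follows that $\delta(X_{n+1})=\delta(E)\ge a(fi)>0$. In particular $X_{n+1}\ne0$, so $i_{n+1}\ne0$ by Lemma 3.3. Finally $a(fi)\ge a(i_{n+1})$, because $i_{n+1}$ is a component of $fi$. This gives (3.2) for $n+1$. \eop

\subsection{} {\bf Proof of Theorem 3.2.} By Lemma 3.4 there is a least $n$ such that $g_n$ is a split monomorphism. It suffices to show that $V_n=0$, for then the $n$-th gluing has all the required properties.

Since $g_n$ is a component of $f_n$, the map $f_n$ is also a split monomorphism. So $i_nv_n=0$ by (3.1), and
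$$M\cong V_n[1]\oplus\cone(i_nu_n').$$
Suppose that $V_n\ne0$. As $M$ is indecomposable, $i_nu_n'$ is an isomorphism. So $i_n$ is a split epimorphism from the indecomposable $P$ onto $X_n$. By Lemma 3.5 it is an isomorphism.

If $n>0$, then $i_n=g_{n-1}\cdots g_0$ shows that $g_0$ is a split monomorphism, against the choice of $n$. If $n=0$, then $u_0'$ is an isomorphism, and $\varphi u_0'=0$ gives $\varphi=0$. This is again a contradiction. \eop

\section{\bf Numbers of parameters}

Here we turn Theorem 3.2 into an upper bound for numbers of parameters, and compare it with the lower bound imposed by wildness.

\subsection{} Work in the setting (K) or (M). Let $I\subseteq J$ be intervals, and let $\mathcal S$ be the class of the indecomposables of $\K^J$ which are not null.

\begin{prop} Assume that there is a finite set $\mathcal P$ of objects such that each null $M\in\K^I$ has a gluing as in Theorem 3.2, lying in $\K^J$, along some $P\in\mathcal P$. Assume also that $\mathcal S$ is negligible. Then for each $\varepsilon>0$ there is a constant $c$ such that, for all $m\ge1$, the objects of $\K^I$ of size at most $m$ are covered by finitely many families of dimension at most $\varepsilon m^2+cm$.
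\end{prop}

\pf Choose $r$ with $|P|\le r$ for all $P\in\mathcal P$, and put $s=1+2r$. Choose $c_1\ge0$ such that
$$p_{\mathcal S,J}(m)\le b(m):=\varepsilon m^2/s^2+c_1m\qquad\mbox{for all }m\ge1.$$
The function $b$ is superadditive, and direct sums of families are parametrized by the products of their bases.

Let $M\in\K^I$ be null with $|M|\le m$. Its gluing has weight at most $sm$, and all indecomposable summands of $X$ and $U[1]$ are in $\mathcal S$. So the pairs $(U,X)$ which occur are covered by finitely many families $(U_v,X_v)_{v\in V}$ of pairs of minimal complexes, with $|U_v|+|X_v|\le sm$ and $\dim V\le b(sm)$.

Fix such a family and a minimal complex $P\in\mathcal P$. The pairs of graded $A$-linear maps $u:U_v\to P$ and $i:P\to X_v$ form a vector space $H$ which does not depend on $v$. It has dimension at most $rsm\dim A$. The triples $(v,u,i)$ such that $u$ and $i$ are chain maps form a closed subvariety of $V\times H$, and the complexes $\cone(iu)$ form a family over it. Hence the null objects of $\K^I$ of size at most $m$ are covered by finitely many families of dimension at most
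$$b(sm)+rsm\dim A=\varepsilon m^2+cm,\qquad c:=s(c_1+r\dim A).$$
The same bound holds for the indecomposables which are not null, since $b(m)\le\varepsilon m^2+cm$. By superadditivity it holds for all objects. \eop

\subsection{} The lower bound is the usual dimension count for wild algebras; compare de la Pe\~na [P].

\begin{lem} Let $A$ be wild or derived wild. Then there are an interval $I$, equal to $[-1,0]$ in the first case, and a constant $r$ with the following property. For every $n\geq 1$, any finite set of families covering the objects of $\K^I$ of size at most $rn$ contains a family of dimension at least $n^2$.
\end{lem}

\pf Take $B$ as in 2.4. Let $R_n=M_n(k)^2$ be the variety of $\Sigma$-module structures on $k^n$. There are $I$ and $r$ such that, for all $n$ and all $T\in R_n$, the object $B\otimes_\Sigma T$ lies in $\K^I$ and has size at most $rn$. In the wild case this follows from (2.1).

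Let $V$ be the disjoint union of the bases of the given families. Let $\Gamma\subseteq R_n\times V$ be the set of the pairs $(T,v)$ such that
$$H^0(Z_v)\cong B\otimes_\Sigma T\ \ \mbox{(wild case)},\qquad Z_v\cong B\otimes_\Sigma T\mbox{ in }\K\ \ \mbox{(derived wild case)}.$$
The first condition asks for a surjection $Z_v^0\to B\otimes_\Sigma T$ inducing an isomorphism on $H^0$. The second asks for two chain maps and two homotopies. So $\Gamma$ is constructible, by Chevalley's theorem.

The projection $\Gamma\to R_n$ is onto, so $\dim\Gamma\ge2n^2$. Each fibre of $\Gamma\to V$ is contained in one $GL_n$-orbit, so $\dim\Gamma\le\dim V+n^2$. Thus $\dim V\ge n^2$. \eop

\begin{cor} Let $A$ be wild or derived wild, and let $I$ be as in Lemma 4.2. If a finite set $\mathcal P$ as in Proposition 4.1 exists, then $\mathcal S$ is not negligible.
\end{cor}

\pf Otherwise $n^2\le\varepsilon r^2n^2+crn$ for all $n$, with $r$ as in Lemma 4.2. This is impossible for $\varepsilon<1/r^2$. \eop

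\section{\bf Calabi-Yau complexes and derived tame algebras}

This section contains the converse of Bautista's theorem. We deduce it from a statement about the Grothendieck group.

\subsection{} Over a derived wild algebra the large families of indecomposables reach all of $K_0(\K)$, in the following sense.

\begin{thm} Let $A$ be connected and derived wild, and let $L$ be a proper subgroup of $K_0(\K)$. Then the indecomposables whose classes are not in $L$ do not form a negligible class.
\end{thm}

\pf We use the setting (K). The class of the non-null indecomposables is closed under shifts. Let $\mathcal T$ be the thick subcategory which it generates. We first show that $\mathcal T=\K$.

Let $M$ be indecomposable, with $\Hom(Y,M)\ne0$ for some $Y\in\mathcal T$. Then $\Hom(P,M)\ne0$ for some non-null indecomposable $P$. If $M$ is not null, it lies in $\mathcal T$ by definition. If it is null, then by Theorem 3.2 it is the cone of a morphism between objects of $\mathcal T$, so again $M\in\mathcal T$. Applying this to $A^{\rm op}$ through the duality $\Hom_A(-,A)$, we reach the same conclusion when $\Hom(M,Y)\ne0$.

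The classes of the indecomposable projective modules generate $K_0(\K)$, so one of these modules is not null. As $A$ is connected, any two of them are linked by a zigzag of non-zero maps. Hence they all lie in $\mathcal T$, and $\mathcal T=\K$.

Thus $A$ lies in the thick subcategory generated by finitely many non-null indecomposables $T_1,\dots,T_l$. So each non-zero $M\in\K$ satisfies $\Hom(T_j[e],M)\ne0$ for some $j$ and $e$. Let $I$ be as in Lemma 4.2. For degree reasons, only finitely many $T_j[e]$ have a non-zero map to an object of $\K^I$. Let $\mathcal P$ be the set of these, and choose $J\supseteq I$ with $P,P[1]\in\K^J$ for all $P\in\mathcal P$. By Theorem 3.2, the set $\mathcal P$ is as in Proposition 4.1. Now apply Corollary 4.3. \eop

\subsection{} For a bounded complex $Z$ put $\chi(Z)=\sum_j(-1)^j\dim H^j(Z)$. We can now characterize the derived tame algebras.

\begin{thm} For any finite-dimensional $k$-algebra $A$ the following are equivalent.

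$(i)$ $A$ is derived tame.

$(ii)$ For each cohomology dimension, almost all indecomposable perfect complexes are $1$-st CY objects.

$(iii)$ For each cohomology dimension, almost all indecomposable perfect complexes are $d$-th CY objects for some odd $d$, which may depend on the complex.

$(iv)$ The indecomposable perfect complexes $Z$ with $\chi(\nu Z)\ne-\chi(Z)$ form a negligible class.
\end{thm}

\pf The implication $(i)\Rightarrow(ii)$ is Theorem 2.2 together with 2.2, and $(ii)\Rightarrow(iii)$ is trivial. If $\nu Z\cong Z[d]$ with $d$ odd, then $\chi(\nu Z)=-\chi(Z)$. So $(iii)\Rightarrow(iv)$ by 2.5.

Assume $(iv)$. This condition passes to the blocks of $A$, so we may assume that $A$ is connected. The map $Z\mapsto\chi(Z)+\chi(\nu Z)$ induces a homomorphism $K_0(\K)\to\mathbb Z$. Its value on $A$ is $2\dim A\ne0$, so its kernel $L$ is a proper subgroup. By Theorem 5.1, $A$ is not derived wild. Hence it is derived tame by Theorem 2.2. \eop

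\subsection{} Let $A$ have finite global dimension, so that $\nu$ is the Serre functor of $\K$. By [CZ], Theorem 4.2, the indecomposable summands of the $d$-th CY objects are the indecomposables with a finite orbit under $[-d]\circ\nu$. More generally, call $Z$ {\em fractionally CY} if $\nu^aZ\cong Z[b]$ for some $a\ge1$ and $b\in\mathbb Z$. This includes the $\tau$-periodic objects. The Coxeter transformation $\Phi$ is the automorphism of $K_0(\K)$ induced by $\nu[-1]$.

\begin{cor} Let $A$ be connected of finite global dimension, and assume that $\Phi$ has infinite order. Then $A$ is derived tame if and only if the indecomposables of $\K$ which are not fractionally CY form a negligible class.
\end{cor}

\pf The ``only if'' part follows from Theorem 2.2. Conversely, let $L$ be the subgroup of the classes with a finite $\Phi$-orbit. It is proper, because $K_0(\K)$ is finitely generated and $\Phi$ has infinite order. If $\nu^aZ\cong Z[b]$, then $\Phi^{2a}[Z]=[Z]$, so $[Z]\in L$. By Theorem 5.1, $A$ is not derived wild. \eop

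\begin{rem} The parity condition in Theorem 5.2$(iii)$ cannot be dropped. Over a symmetric algebra every non-zero perfect complex is a $0$-th CY object, while $k[x]/(x^3)$ is derived wild ([BDF]).
\end{rem}

\section{\bf Algebras whose Auslander-Reiten translation preserves almost all dimensions}

We now come to modules, where the setting (M) gives a purely numerical test for tameness.

\begin{thm} For any finite-dimensional $k$-algebra $A$ the following are equivalent.

$(i)$ $A$ is tame.

$(ii)$ For each $d$, almost all indecomposable modules $M$ of dimension $d$ satisfy $\tau M\cong M$.

$(iii)$ For each $d$, almost all indecomposable modules $M$ of dimension $d$ satisfy $\dim\tau M=d$.

$(iv)$ The indecomposable modules $M$ with $\dim\tau M\ne\dim M$ form a negligible class.

\vskip4pt
In particular, if $A$ is wild, then there is $\varepsilon>0$ such that, for infinitely many $d$, the indecomposable modules $M$ with $\dim M\le d$ and $\dim\tau M\ne\dim M$ depend on at least $\varepsilon d^2$ parameters.
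\end{thm}

\pf The implication $(i)\Rightarrow(ii)$ is Theorem 2.1, and $(ii)\Rightarrow(iii)$ is trivial. By 2.5, $(iii)\Rightarrow(iv)$.

Assume that $A$ is not tame, so that it is wild by Theorem 2.1. Use the setting (M), with $I=J=[-1,0]$, and let $\mathcal P$ be a set of representatives of the indecomposable projective modules. By 2.3 every null object is a non-zero module, so it receives a non-zero map from some $P\in\mathcal P$. By Theorem 3.2, the set $\mathcal P$ is as in Proposition 4.1. By Corollary 4.3, the non-null indecomposables of $\K^{[-1,0]}$ do not form a negligible class. Apart from the finitely many objects $P[1]$, these are the modules in $(iv)$. So $(iv)$ fails. The last assertion follows from this and (2.1). \eop

If $A$ is self-injective, its stable category has Serre functor $[1]\circ\tau$. So the $1$-st CY modules in the sense of [CZ] are the non-zero modules $M$ with $\tau M\cong M$. Theorem 6.1 then says that $A$ is tame exactly when almost all indecomposable modules of each dimension have the same dimension as their translates, and that in this case almost all of them are $1$-st CY modules.

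\begin{rem} $(i)$ In Theorem 6.1$(ii)$ one cannot replace $\tau M\cong M$ by $\tau$-periodicity. The preprojective algebra of type $A_n$ is wild for $n\ge6$, and all its indecomposable non-projective modules satisfy $\tau^6M\cong M$ (see [GLS]). Theorem 6.1 shows that, even for these algebras, the dimension is not constant along the $\tau$-orbits of large families of modules.

$(ii)$ The proof uses more than the existence of almost split sequences, as it must in view of the example in [BCLZ]. It needs the formula $\tau M=H^{-1}(\nu M)$, and the projective module $P$ of positive defect with which the induction (3.2) starts.
\end{rem}

\end{document}
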